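\documentclass[twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ac}{\mathbb{A}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title[Joinings of Poisson suspensions]{Joinings of Poisson suspensions over horocycle flows and over Chacon infinite transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ergodic joinings, of every order, of the Poisson suspensions of horocycle flows on a class of hyperbolic surfaces of infinite area, which contains all infinite nilpotent covers of compact surfaces. All of them are \emph{Poisson joinings}: the only possible interaction between the processes is to share particles. The same holds over Chacon infinite transformation, in spite of the weird invariant measures of its Cartesian powers. It follows that the suspension of the horocycle flow on a $\ZZ$- or $\ZZ^2$-cover determines the surface and the density of particles, and that the suspension of Chacon infinite transformation is prime and has trivial centralizer.

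The proof uses neither spectral theory nor a classification of the invariant measures of Cartesian powers. It rests on a general criterion, according to which a finite tuple of particles can only depend on a bounded number of independent sources.
\end{abstract}

\maketitle

\section{Poisson suspensions over two kinds of infinite systems}

\subsection{Introduction}

Ratner proved that the ergodic joinings of horocycle flows on surfaces of finite area are algebraic~\cite{Ratner}. This was extended to some surfaces of infinite area by Mohammadi and Oh~\cite{MO} and by Pan~\cite{Pan}. When the area is infinite, the natural \emph{probability} preserving system attached to the flow is its Poisson suspension, an ideal gas of infinitely many particles moving along horocycles. One may ask whether the rigidity of one particle survives in the gas. The expected answer is that all ergodic joinings are \emph{Poisson joinings}, a notion introduced in~\cite{DFLP,Roy}. For self-joinings this is the $\mathcal{P}a\mathcal{P}$ property of~\cite{sushis}, the counterpart of the GAG property of Gaussian systems~\cite{LPT}.

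Two ways of controlling the joinings of a suspension have been used so far. The first one is spectral, and needs a singular spectrum to separate the chaoses~\cite{Roy,PR}. The second one is due to Janvresse, Roy and de la Rue~\cite{sushis}. It applies when, on all Cartesian powers of the base, the boundedly finite invariant measures with absolutely continuous marginals are sums of products of graph measures. Their first candidate was Chacon infinite transformation of~\cite{AFS}. They classified the invariant measures of its powers in~\cite{JRR} and found \emph{weird} ones, which Danilenko~\cite{Danilenko} combined into a measure with absolutely continuous marginals. So this transformation fails the hypothesis, and another one was designed to satisfy it~\cite{nfc}. For horocycle flows neither method is available: the spectrum is Lebesgue, and we know of no classification of the invariant Radon measures of Cartesian powers.

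We prove in Theorem~\ref{thm:main} that all ergodic joinings of the suspensions are nevertheless Poisson, both over horocycle flows and over Chacon infinite transformation. The surfaces are those of infinite area, bounded geometry and subexponential growth on which the horocycle flow is ergodic. As far as we know, this is the first such classification for a gas of geometric origin. Section~\ref{sec:consequences} draws the consequences for isomorphisms, disjointness, centralizers and factors.

The proof has two parts. In Section~\ref{sec:joinings} we introduce property~(J), an infinite measure relative of the joining primeness of Lema\'nczyk, Parreau and Roy~\cite{LPR}. They play it against infinite divisibility to get disjointness. We play it against a random colouring of the particles, and find that a singular correlation always goes through a pair of partners. In Section~\ref{sec:shearing} we establish~(J) with the shearing arguments of Chacon and Ratner. In a Cartesian power, shearing cannot be observed at every scale, and this is where weird measures come from. But it can be observed at a positive proportion of the scales. This makes every singular equivariant random measure live on a porous set, and sufficiently many independent porous sets do not meet.

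Appendix~\ref{app} contains a criterion for an equivariant point process to be Poisson. It adapts a moment argument of~\cite{sushis}.

\subsection{Construction of the systems}

Time is a group $\Ac$, equal to $\ZZ$ or $\RR$. A \emph{system} $(X,\mu,T)$ is a standard Borel space with a $\sigma$-finite measure and a measure preserving Borel action $(T^t)_{t\in\Ac}$. All actions are denoted by $T$, and products carry the diagonal action. On a product of $k$ systems, the \emph{shift} by $b\in\Ac^k$ is
\[ S^b(x_1,\ldots,x_k):=(T^{b_1}x_1,\ldots,T^{b_k}x_k). \]
A \emph{joining} of two infinite systems $(X,\mu)$ and $(Y,\nu)$ is an invariant measure on $X\times Y$ whose marginals are finite positive multiples of $\mu$ and $\nu$. A measure is \emph{finite-to-one} (resp. \emph{one-to-one}) over $X$ if its conditional measures over $X$ have finite support (resp. are Dirac masses).\subsubsection*{Chacon infinite transformation}
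Here $\Ac=\ZZ$, $X=\RR_+$ and $\mu$ is Lebesgue measure. Tower~$0$ is $[0,1)$, of height $h_0=1$. To get tower~$m+1$, cut tower~$m$ into three subcolumns, put one spacer on the second and $3h_m+1$ spacers on the third, and stack from left to right. Thus $h_{m+1}=2(3h_m+1)$, the levels of tower~$m$ are triadic intervals of length $3^{-m}$, and for $m\ge1$ the interval $[0,1)$ lies in the lower half of tower~$m$. We write $t_m(x)\in\{1,2,3\}$ for the subcolumn of tower~$m$ containing $x$. We remove the triadic rationals, so that $T$ is a homeomorphism. All Cartesian powers are conservative and ergodic~\cite{AFS}. Every self-joining is a combination of the graph measures $\Delta_j$ of the powers $T^j$, and its two marginals are equal~\cite[Proposition~4.1]{JRR}.

\subsubsection*{Horocycle flows}
Here $\Ac=\RR$. In $G:=\mathrm{PSL}_2(\RR)$, set
\[ u_t:=\mat1t01,\qquad a_t:=\mat{e^{t/2}}00{e^{-t/2}},\qquad v_t:=\mat10t1 . \]
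If $\Gamma<G$ is discrete and torsion-free, the horocycle flow of the surface $\Gamma\backslash\mathbb H^2$ is $T^tx:=xu_t$ on $X:=\Gamma\backslash G$, with the Haar measure.

\begin{definition}
A hyperbolic surface of infinite area is \emph{moderate} if its injectivity radius is bounded away from $0$ and $\infty$, its balls of radius $R$ around a given point have area $e^{o(R)}$, and its horocycle flow is ergodic.
\end{definition}

Infinite abelian covers, and more generally infinite nilpotent covers, of compact hyperbolic surfaces are moderate. For the ergodicity, see~\cite{BL,Kaimanovich,Babillot}.

\subsubsection*{Suspensions}
The \emph{Poisson suspension} of $(X,\mu,T)$ is the space $X^*$ of countable configurations of points of $X$, with the law $\mu^*$ of the Poisson process of intensity $\mu$ and the action obtained by moving all points by $T$. It is ergodic when $\mu$ is infinite and ergodic. For a configuration $\omega$, we denote by $\omega^{(k)}$ the counting measure on the $k$-tuples of distinct points of $\omega$. A point process $N$ is Poisson of intensity $\mu$ if and only if $\EE[N^{(k)}]=\mu^{\otimes k}$ for all $k$. If the points of such a process receive independent uniform colours in $\{1,\ldots,n\}$, the colour classes are independent Poisson processes of intensity $\mu/n$. (See~\cite[Chapters~4 and~5]{LP}.)

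\section{Ergodic joinings of the suspensions}
\label{sec:joinings}

\subsection{Poisson joinings}

Let $(X_i,\mu_i,T)$, $1\le i\le r$, be systems. For a nonempty $I\subset\{1,\ldots,r\}$, set $X^I:=\prod_{i\in I}X_i$.

\begin{definition}
A joining $(N_1,\ldots,N_r)$ of the suspensions is a \emph{Poisson joining} if there are independent Poisson processes on the spaces $X^I$, with invariant intensities $\kappa_I$, such that each $N_i$ is the superposition of the projections on $X_i$ of the processes with $I\ni i$.
\end{definition}

Any invariant measures $\kappa_I$ such that, for each $i$, the marginals on $X_i$ add up to $\mu_i$ define a Poisson joining.

\begin{theo}
\label{thm:main}
Let $r\ge2$. Assume that either
\begin{enumerate}
\item each $X_i$ is Chacon infinite transformation, or
\item each $X_i$ is the horocycle flow of a moderate surface,
\end{enumerate}
and let $\mu_i$ be any positive multiple of the Lebesgue, resp. Haar, measure. Then every ergodic joining of the Poisson suspensions of $(X_1,\mu_1),\ldots,(X_r,\mu_r)$ is a Poisson joining.
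\end{theo}

We will deduce this from a general criterion. In the next definition, the marginal on $\prod_i\Omega_i$ is not required to be $\sigma$-finite.

\begin{definition}
\label{def:J}
An ergodic system $(Z,\zeta,T)$ has \emph{property~\textup{(J)}} if there is an integer $n$ for which the following holds. Let $(\Omega_i,P_i,T)$, $1\le i\le n$, be probability preserving systems. Let $\lambda$ be an invariant measure on $Z\times\prod_i\Omega_i$, whose marginal on $Z$ is at most $\zeta$ and whose marginal on $\prod_i\Omega_i$ is absolutely continuous with respect to $\bigotimes_iP_i$. If, for every $i$, the marginal of $\lambda$ on $Z\times\Omega_i$ is singular with respect to $\zeta\otimes P_i$, then $\lambda=0$.
\end{definition}

\begin{theo}
\label{thm:criterion}
Let $(X_i,\mu_i,T)$, $1\le i\le r$, be infinite measure preserving systems such that
\begin{itemize}
\item[(H1)] every finite product of these systems, repetitions being allowed, is conservative, ergodic and has property~\textup{(J)};
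\item[(H2)] every ergodic joining of $X_i$ and $X_j$ is finite-to-one over $X_i$, and is one-to-one over $X_i$ if $\Ac=\ZZ$.
\end{itemize}
Then every ergodic joining of their Poisson suspensions is a Poisson joining.
\end{theo}

Both hypotheses are insensitive to multiplying the measures by constants. They are checked in Section~\ref{sec:shearing}, which proves Theorem~\ref{thm:main}.

\subsection{Technical lemmas}

We assume (H1). A \emph{union} will mean a finite disjoint union of systems $(X_i,c\mu_i)$ with $c>0$, called its \emph{pieces}. In the next two lemmas, $(Z,\zeta)$ is a finite product of such pieces and $(Y,\nu)$ is a union.

\begin{lemma}
\label{lemma:thin}
An invariant measure on $Z\times Y$ which is absolutely continuous with respect to $\zeta\otimes\nu$, and whose marginal on $Z$ is $\sigma$-finite, is zero.
\end{lemma}

\begin{proof}
By ergodicity, it is a multiple of $\zeta\otimes\nu$ over each piece of $Y$. These pieces have infinite measure.
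\end{proof}

The singular part of a $\sigma$-finite invariant measure, with respect to another one, is invariant. It is therefore carried by a strictly invariant null set of the latter.

\begin{lemma}
\label{lemma:key}
Let $n$ be given by property~\textup{(J)} for $Z$. Let $\lambda$ be an invariant measure on $Z\times Y^*$, whose marginal on $Z$ is at most $\zeta$ and whose marginal on $Y^*$ is absolutely continuous with respect to $\nu^*$. Assume that the measures
\[ M_l:=\int \delta_x\otimes\omega^{(l)}\,d\lambda(x,\omega) \]
are $\sigma$-finite. Let $R_l\subset Z\times Y^l$ be an invariant $\zeta\otimes\nu^{\otimes l}$-null set carrying the singular part of $M_l$. Then, for $\lambda$-almost every $(x,\omega)$,
\begin{itemize}
\item[(i)] fewer than $n$ points $z\in\omega$ satisfy $(x,z)\in R_1$;
\item[(ii)] if $z_1,\ldots,z_l$ are distinct points of $\omega$ with $(x,z_1,\ldots,z_l)\in R_l$, then $(x,z_j)\in R_1$ for some $j$.
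\end{itemize}
\end{lemma}

\begin{proof}
Fix $l$. Call \emph{edge} of $(x,\omega)$ a set of $l$ points of $\omega$ which, in some order, satisfy $(x,z_1,\ldots,z_l)\in R_l$. Colour the points of $\omega$ independently and uniformly with $n$ colours. This lifts $\lambda$ to an invariant measure on $Z\times(Y^*)^n$, whose marginal on $(Y^*)^n$ is absolutely continuous with respect to $P^{\otimes n}$, where $P:=(\nu/n)^*$. Restrict it to the invariant event that each colour class contains an edge. Under $\zeta\otimes P$ there is almost surely no edge, so the $n$ marginals of the restriction on $Z\times Y^*$ are singular. By~(J), the event is null. On the other hand, if $(x,\omega)$ has $n$ disjoint edges, the event has conditional probability at least $n^{-nl}$. Hence almost no $(x,\omega)$ has $n$ disjoint edges. For $l=1$, this is~(i).

Call \emph{cover} a subset of $\omega$ meeting all edges. The union of a maximal family of disjoint edges is a cover, so the minimal cardinality $c$ of a cover is less than $nl$. There are at most $l^c$ covers of cardinality $c$. Indeed, each of them can be built in $c$ steps, by taking the first edge not yet met (in a fixed enumeration) and adding one of its $l$ points. Let $B(x,\omega)$ be the union of these covers. This set is equivariant, has bounded cardinality, and meets every edge. The measure
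\[ \int\sum_{z\in B(x,\omega)}\delta_{(x,z)}\,d\lambda(x,\omega) \]
is invariant, is at most $M_1$, and has a $\sigma$-finite marginal on $Z$. Its restriction to the complement of $R_1$ is absolutely continuous, hence zero by Lemma~\ref{lemma:thin}. So $(x,z)\in R_1$ for all $z\in B(x,\omega)$, which gives~(ii).
\end{proof}

\begin{prop}
\label{prop:partners}
Let $(N,N')$ be a joining of the suspensions of two unions $(X,\mu)$ and $(Y,\nu)$. There is an invariant set $R\subset X\times Y$ such that, if we call $x\in N$ and $z\in N'$ \emph{partners} when $(x,z)\in R$, then
\begin{itemize}
\item[(a)] almost surely, each point has at most one partner;
\item[(b)] for all $k,l$, the restriction of $M_{k,l}:=\EE[N^{(k)}\otimes N'^{(l)}]$ to the tuples containing no pair of partners is absolutely continuous with respect to $\mu^{\otimes k}\otimes\nu^{\otimes l}$.
\end{itemize}
\end{prop}

\begin{proof}
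The measures $M_{k,l}$ are $\sigma$-finite because Poisson variables have moments of all orders. Let $R$ be an invariant $\mu\otimes\nu$-null set carrying the singular part of $M_{1,1}$. Lemma~\ref{lemma:key} applies to $\EE[N^{(k)}\otimes\delta_{N'}]$ over each of the finitely many products of pieces which make up $X^k$. It also applies with $N$ and $N'$ exchanged.

By~(i), used in both directions, the number of partners of a point is bounded by a constant $C$. Consider the expected counting measure of the pairs $(z,z')$ of distinct points of $N'$ having a common partner. It is invariant, it is at most $\nu\otimes\nu$, and its first marginal is at most $C^2\nu$. By Lemma~\ref{lemma:thin} it is zero. The same holds for $N$, and (a) follows.

Now apply~(ii) to $\EE[N'\otimes\delta_N]$. It shows that the singular part of $M_{k,1}$ is carried by the invariant null set
\[ \{(x_1,\ldots,x_k,z):\ (x_i,z)\in R\text{ for some }i\}. \]
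We may thus take this set as $R_1$ when applying~(ii) to $\EE[N^{(k)}\otimes\delta_{N'}]$. We get that the singular part of $M_{k,l}$ is carried by tuples in which $(x_i,z_j)\in R$ for some $i$ and $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

Let $(N_1,\ldots,N_r)$ be an ergodic joining. We construct inductively equivariant subsets $N_i^0\subset N_i$ which are independent Poisson processes. Their intensities are multiples of the $\mu_i$, possibly zero. We start with $N_1^0:=N_1$.

Assume that $N_1^0,\ldots,N_{i-1}^0$ are constructed. Together they form a Poisson process $N$ on a union. Apply Proposition~\ref{prop:partners} to $(N,N_i)$, and let $N_i^0$ be the set of points of $N_i$ with no partner. By~(b), all the measures $\EE[N^{(k)}\otimes (N_i^0)^{(l)}]$ are absolutely continuous. They are invariant, so by~(H1) their densities are constant on each product of pieces. Theorem~\ref{thm:poisson}, with $\pi$ the identity, shows that $N$ and $N_i^0$ together form a Poisson process. This completes the induction.

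To each $x\in N_j^0$ we attach its \emph{cluster}, made of $x$ and of the partners it receives in the processes $N_i$, $i>j$. By~(a), the cluster is a point of $X^I$ for some $I$ with $\min I=j$, and each point of each $N_i$ belongs to exactly one cluster. The clusters form an equivariant point process $\mathcal S$ on $\bigsqcup_IX^I$. Let $\pi$ map a point of $X^I$ to its coordinate of index $\min I$. Then $\pi$ maps $\mathcal S$ bijectively onto the Poisson process $N_1^0\sqcup\cdots\sqcup N_r^0$.

Let $\kappa_I$ be the intensity of $\mathcal S$ on $X^I$. For $i\in I$, its marginal on $X_i$ is at most $\mu_i$. As $\mu_i$ is ergodic, almost every ergodic component of $\kappa_I$ projects onto a multiple of $\mu_i$. The two-dimensional marginals of such a component are therefore ergodic joinings. By~(H2), the component is finite-to-one over $X_{\min I}$, and one-to-one if $\Ac=\ZZ$. Theorem~\ref{thm:poisson} now shows that $\mathcal S$ is Poisson, so the joining is a Poisson joining. \qed

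\section{Porous sets and shearing}
\label{sec:shearing}

\subsection{Porous sets}

A \emph{grid} in $(Z,\zeta)$ consists of a set $K$ of finite positive measure, a probability measure $\eta$ equivalent to $\zeta|_K$, and nested partitions of $K$ into \emph{cells} of level $m\ge0$. The only cell of level $0$ is $K$, and each cell splits into $D\ge2$ \emph{children} of equal $\eta$-measure.

\begin{definition}
Let $\Omega$ be a standard Borel space and $c>0$. A Borel set $L\subset K\times\Omega$ is \emph{$c$-porous} if, for every $(x,\omega)\in L$, the set of $m$ such that the cell of level $m$ containing $x$ has a child disjoint from $L_\omega:=\{y:(y,\omega)\in L\}$ has lower density at least $c$.
\end{definition}

Given $L$ and $\omega$, say that a cell is \emph{marked} if one of its children is disjoint from $L_\omega$. Let $U_M(\omega)$ be the union of the cells of level $M$ which meet $L_\omega$ and have at least $cM/2$ marked ancestors. It depends on $\omega$ in a universally measurable way. If $L$ is $c$-porous and $(x,\omega)\in L$, then $x\in U_M(\omega)$ for all large $M$. Moreover
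\begin{equation}
\label{eq:small}
\eta(U_M(\omega))\le\varepsilon^{2M},\qquad\text{where }\varepsilon:=(1-1/D)^{c/4}.
\end{equation}
Indeed, follow the cells containing an $\eta$-random point. The quantity which equals $(1-1/D)^{-j}$ when the current cell meets $L_\omega$ and has $j$ marked ancestors, and $0$ when it does not meet $L_\omega$, is a supermartingale. In particular, the fibres of a porous set are $\eta$-null.

\begin{lemma}
\label{lemma:porous}
Let $n$ be such that $D\varepsilon^n<1$. For $1\le i\le n$, let $(\Omega_i,P_i)$ be a probability space and let $L_i\subset K\times\Omega_i$ be $c$-porous. Let $\lambda$ be a measure on $K\times\prod_i\Omega_i$ whose marginals on $K$ and on $\prod_i\Omega_i$ are absolutely continuous with respect to $\eta$ and $\bigotimes_iP_i$. Then
\[ \lambda\bigl\{(x,\omega_1,\ldots,\omega_n):\ (x,\omega_i)\in L_i\text{ for all }i\bigr\}=0. \]
\end{lemma}

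\begin{proof}
Let $U_{i,M}$ be the random sets attached to $L_i$. Call a cell of level $M$ \emph{light} if, for each $i$, it is contained in $U_{i,M}$ with $P_i$-probability at most $\varepsilon^M$. By~\eqref{eq:small} and Markov's inequality, the other cells have total measure at most $n\varepsilon^M$. So $\eta$-almost every $x$ lies in a light cell at all large levels.

By independence, the probability that some light cell of level $M$ is contained in all the $U_{i,M}(\omega_i)$ is at most $D^M\varepsilon^{nM}$. Hence, for $\bigotimes_iP_i$-almost every $\omega$, this happens for finitely many $M$ only. A point of the set in the statement violates one of these two almost sure properties.
\end{proof}

\subsection{A shearing lemma}
\label{sec:setting}

Let $(Z,\zeta,T)$ be a conservative product of $k$ systems, all equal to Chacon infinite transformation or all horocycle flows. We do not assume it to be ergodic. Fix Borel sets $K\subset K^+\subset Z$ of finite positive measure. Let $\Omega$ be a standard Borel space with a Borel action of $\Ac$. We give $\Omega$ a compact metric topology generating its Borel structure, for which the action need not be continuous. Shifts act on $Z\times\Omega$ through the first coordinate. They are homeomorphisms and commute with $T$.

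Let $\lambda$ be an invariant measure on $Z\times\Omega$ whose marginal on $Z$ is at most $\zeta$. It is conservative. For an interval $J\ni0$, let $\Sigma_Jf(p)$ be the integral, or the sum, of $f(T^tp)$ over $t\in J$. By Hopf's ratio ergodic theorem~\cite{Aaronson}, for $f\in L^1(\lambda)$ and for almost every $p$ in the invariant hull $E_K$ of $K\times\Omega$,
\begin{equation}
\label{eq:Hopf}
\frac{\Sigma_Jf(p)}{\Sigma_J\ind{K\times\Omega}(p)}\xrightarrow[|J|\to\infty]{}\Theta_p(f).
\end{equation}
Here $\Theta_p$ is the ergodic component of $p$, normalized by $\Theta_p(K\times\Omega)=1$. For every invariant $E\subset E_K$,
\begin{equation}
\label{eq:decomposition}
\lambda|_E=\int_{E\cap(K\times\Omega)}\Theta_p\,d\lambda(p).
\end{equation}

We use as \emph{test functions} the elements of $C_c(Z\times\Omega)$ in the horocycle case. In the Chacon case we use the products of a continuous function on $\Omega$ with the indicator of a shifted product of levels of towers. In both cases the family is stable under shifts, and a countable subfamily determines the measures. We call $p$ \emph{generic} if~\eqref{eq:Hopf} holds, with finite limits, for all test functions. Almost every point of $E_K$ is generic. Since $\Sigma_Jf(S^bp)=\Sigma_J(f\circ S^b)(p)$, we have:
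\begin{equation}
\label{eq:generic}
\text{if $p$ and $S^bp$ are generic, then $\Theta_{S^bp}$ is proportional to $S^b_*\Theta_p$.}
\end{equation}
Finally, consider the closed subgroup
\[ V(p):=\{b\in\Ac^k:\ S^b_*\Theta_p\text{ is proportional to }\Theta_p\}. \]

\begin{lemma}
\label{lemma:shear}
Almost all of $K\times\Omega$ is covered by countably many compact sets $L$ of generic points with the following property. Let $p_n=(x_n,\omega_n)$ and $q_n=(x'_n,\omega_n)$ be points of $L$ converging to the same point $p$, and let $B\subset\Ac^k$. Assume that there are intervals $J_n\ni0$, with $|J_n|\to\infty$, and Borel sets $W_n\subset J_n$ such that
\begin{itemize}
\item[(a)] at least half of the times $t\in J_n$ for which $T^tx_n\in K$ belong to $W_n$;
\item[(b)] for $t\in J_n$, if one of $T^tx_n$, $T^tx'_n$ is in $K$, the other one is in $K^+$;
\item[(c)] if $t_n\in W_n$, every limit point $(y,y')$ of $(T^{t_n}x_n,T^{t_n}x'_n)$ satisfies $y'=S^by$ for some $b\in B$.
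\end{itemize}
Then $V(p)\cap B\neq\emptyset$.
\end{lemma}

\begin{proof}
By Lusin's theorem, almost all of $(K^+\times\Omega)\cap E_K$ is covered by increasing compact subsets $Q_j$ of generic points, on which $p\mapsto\Theta_p(f)$ is continuous for all $f$ in the countable determining family. Let $F_j$ be the complement of $Q_j$ in $(K^+\times\Omega)\cap E_K$. For almost every $p$, $\Theta_p(K^+\times\Omega)$ is finite and $\Theta_p(F_j)\to0$. So for almost every $p\in K\times\Omega$ there are integers $M,j\ge1$ such that $p\in Q_j$ and, whenever $|J|\ge j$,
\[ 0<\Sigma_J\ind{K^+\times\Omega}(p)\le M\,\Sigma_J\ind{K\times\Omega}(p),\qquad
\Sigma_J\ind{F_j}(p)\le\frac1{8M}\,\Sigma_J\ind{K\times\Omega}(p). \]
We take for $L$ compact sets on which fixed values of $M$ and $j$ work.

Let $n$ be large and set $\Phi:=\Sigma_{J_n}\ind{K\times\Omega}(p_n)$. During $J_n$, the orbit of $p_n$ spends a time at most $\Phi/8$ in $F_j$. So does the orbit of $q_n$, because (b) gives
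\[ \Sigma_{J_n}\ind{K\times\Omega}(q_n)\le\Sigma_{J_n}\ind{K^+\times\Omega}(p_n)\le M\Phi . \]
By (a) and (b), both orbits are in $K^+\times\Omega$ on a subset of $W_n$ of size at least $\Phi/2$. Hence there is $t_n\in W_n$ such that $T^{t_n}p_n$ and $T^{t_n}q_n$ are both in $Q_j$.

These two points have the same coordinate in $\Omega$. By~(c), along a subsequence they converge to points $p'$ and $S^bp'$ of $Q_j$, with $b\in B$. Since $\Theta$ is constant along orbits and continuous on $Q_j$, we get $\Theta_{p'}=\Theta_p=\Theta_{S^bp'}$. By~\eqref{eq:generic}, $b\in V(p)$.
\end{proof}

In both examples we will exhibit a grid on $K$ and a constant $c>0$ for which the following holds.
\begin{itemize}
\item[(P)] For all $\Omega$ and $\lambda$ as above, almost all of $\{p\in K\times\Omega:V(p)\neq\Ac^k\}$ is covered by countably many $c$-porous sets.
\end{itemize}

\begin{lemma}
\label{lemma:PtoJ}
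If $\zeta$ is ergodic and \textup{(P)} holds, then $Z$ has property~\textup{(J)}.
\end{lemma}

\begin{proof}
Let $\lambda$ be as above, and assume that its marginal on $\Omega$ is absolutely continuous with respect to a probability measure $P$. Almost every $\Theta_p$ projects onto a multiple of $\zeta$. If $V(p)=\Ac^k$, it follows that $\Theta_p$ is invariant under shifts. Its conditional measure over $x\in Z$ is then a shift-invariant function of $x$, so $\Theta_p$ is the product of $\zeta$ with a finite measure. By~\eqref{eq:decomposition}, the restriction of $\lambda$ to $\{V=\Ac^k\}$ has the form $\zeta\otimes Q$, and $Q\ll P$. Hence, if $\lambda$ is singular with respect to $\zeta\otimes P$, then almost all of $K\times\Omega$ is covered by countably many $c$-porous sets.

Now take $n$ as in Lemma~\ref{lemma:porous}, and $\lambda$ as in Definition~\ref{def:J}. Apply the above to its $n$ marginals on the spaces $Z\times\Omega_i$. Lemma~\ref{lemma:porous} gives $\lambda(K\times\prod_i\Omega_i)=0$. The marginal of $\lambda$ on $Z$ is a multiple of $\zeta$, so $\lambda=0$.
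\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}, Chacon case}

Hypothesis (H2) and the ergodicity in (H1) were recalled in Section~1.2. It remains to prove~(P) for $Z=X^k$.

Call \emph{$m$-box} a product of $k$ levels of tower~$m$. Let $K:=[0,1)^k$. The cells of level $m$ are the $m$-boxes contained in $K$, so that $D=3^k$. Let $e_1,\ldots,e_k$ be the canonical basis of $\ZZ^k$, and let $K^+$ be the union of $K$ and the sets $S^{\pm e_i}K$. We say that $m$ is \emph{good} for $x\in K$ if $t_m(x_j)=1$ for all $j$. By the law of large numbers, the good integers have density $c:=3^{-k}$ for almost every $x$.

If $V(p)\ne\ZZ^k$, then $e_i\notin V(p)$ for some $i$. So it is enough to consider a compact subset $L$ of one of the sets of Lemma~\ref{lemma:shear}, on which the good integers have density $c$ and $e_i\notin V(p)$ for a fixed $i$. We claim that, for $m$ large enough, if $(x,\omega)\in L$ and $m$ is good for $x$, then $L_\omega$ contains no point $x'$ of the $m$-box of $x$ such that
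\[ t_m(x'_i)=2,\qquad t_m(x'_j)=1\quad(j\ne i). \]
This will show that $L$ is $c$-porous.

Consider such a pair $x,x'$, with $m\ge1$. Let $\ell_j\in[0,h_m/2)$ be the height of $x_j$ in tower~$m$. Let
\[ I:=[-\min\ell_j,\ h_m/2-1-\max\ell_j],\qquad W:=I+h_m, \]
and let $J$ be the smallest interval containing $I$ and $W$. There is no spacer on the first subcolumn, so $T^tx$ and $T^{t+h_m}x$ are in the same $m$-box for $t\in I$. For $t$ between $I$ and $W$, some coordinate of $T^tx$ is in the upper half of tower~$m$, so that $T^tx\notin K$. This gives condition~(a) of Lemma~\ref{lemma:shear}.

There is one spacer on the second subcolumn. Hence, for $t\in J$, the point $T^tx$ is in the same $m$-box as $T^tx'$ if $t<h_m-\ell_i$, and in the same $m$-box as $S^{e_i}T^tx'$ otherwise. The latter case contains all $t\in W$. As $K$ and $S^{e_i}K$ are unions of $m$-boxes, we get~(b). If such pairs existed for infinitely many $m$, condition~(c) would hold with $B=\{-e_i\}$. After extracting a convergent subsequence, Lemma~\ref{lemma:shear} would give $p\in L$ with $e_i\in V(p)$. This contradiction proves the claim. \qed

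\subsection{Proof of Theorem~\ref{thm:main}, horocycle case: hypothesis (H1)}

Let $Z$ be a product of $k$ horocycle flows of moderate surfaces. For $g=\left(\begin{smallmatrix}g_1&g_2\\g_3&g_4\end{smallmatrix}\right)$ we have
\begin{equation}
\label{eq:drift}
u_{-t}\,g\,u_t=\mat{g_1-g_3t}{\ g_2+(g_1-g_4)t-g_3t^2}{g_3}{g_4+g_3t}.
\end{equation}
Fix any $x^0\in Z$. For $w\le1/2$ small enough, we have coordinates on
\[ K:=\bigl\{(x^0_j\,v_{r_j}a_{\tau_j}u_{s_j})_{1\le j\le k}:\ r_j,\tau_j,s_j\in[0,w)\bigr\}. \]
Let $\eta$ be the normalized Lebesgue measure in these coordinates, and set $\Lambda:=10^5k$. The cells of level $m$ are obtained by cutting the range of each $r_j$ into $\Lambda^{2m}$ equal intervals, and the range of each $\tau_j$ and $s_j$ into $\Lambda^m$ equal intervals. Thus $D=\Lambda^{4k}$. Let $K^+:=K\mathcal U$, where $\mathcal U$ is a compact symmetric neighbourhood in $G^k$ of $\{(u_{b_j})_j:|b_j|\le1\}$.

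Let $\Phi(x,H)$ be the Lebesgue measure of $\{t\in[-H,H]:T^tx\in K\}$. We say that $m$ is \emph{good} for $x$ if
\[ \Phi(x,\Lambda^m)\ge2\,\Phi(x,\Lambda^m/1000), \]
and \emph{bad} otherwise.

\begin{lemma}
\label{lemma:good}
For almost every $x\in K$, the good integers have lower density at least $1/2$.
\end{lemma}

\begin{proof}
Fix $x\in Z$ and $m$, and set $\rho:=\Lambda^m/1000$. Suppose that $m$ is bad for $T^tx$ and for $T^{t'}x$, with $2\rho<|t-t'|\le\Lambda^m/2$. Let $\phi$ and $\phi'$ be the times spent in $K$ during the intervals of radius $\rho$ around $t$ and $t'$. These two intervals are disjoint, and both are contained in the interval of radius $\Lambda^m$ around either point. So $\phi+\phi'<2\phi$ and $\phi+\phi'<2\phi'$, which is absurd.

Therefore, inside an interval of length $\Lambda^m$, the times $t$ such that $m$ is bad for $T^tx$ lie in two intervals of length $2\rho$. They meet at most a proportion $4/1000+4/\Lambda\le1/100$ of its $\Lambda$ subintervals of length $\Lambda^{m-1}$.

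Let $B_M$ be the set of points of $K$ for which at least $M/2$ integers in $\{1,\ldots,M\}$ are bad. Summing over the possible sets of bad integers, we get for every $x\in Z$
\[ \mathrm{Leb}\{t\in[0,\Lambda^M):\ T^tx\in B_M\}\le2^M\,100^{-M/2}\Lambda^M=5^{-M}\Lambda^M. \]
The left side vanishes outside $K_M:=\bigcup_{0\le t\le\Lambda^M}T^{-t}K$. Integrating over $x$ gives $\zeta(B_M)\le5^{-M}\zeta(K_M)$. A horocyclic arc of length $t$ has diameter at most $2\log(1+t)$, so the growth assumption gives $\zeta(K_M)=e^{o(M)}$. We conclude by the Borel--Cantelli lemma.
\end{proof}

In particular $\Phi(x,H)\to\infty$ for almost every $x\in K$. Since $x^0$ is arbitrary, $Z$ is conservative, and Section~\ref{sec:setting} applies.

\begin{prop}
\label{prop:P}
Property \textup{(P)} holds with $c=1/2$.
\end{prop}

\begin{proof}
Assume that $V(p)\ne\RR^k$. Then some nonzero linear form vanishes on $V(p)$ near the origin. Let $i$ be the index of its largest coefficient in absolute value. The form does not vanish at any $b\neq0$ such that $|b_j|\le|b_i|/2k$ for all $j\ne i$. Hence, if $m_1$ is large enough and $\delta:=w\Lambda^{-m_1}$, the group $V(p)$ misses the compact set
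\[ B:=\bigl\{b:\ \delta/4000\le|b_i|\le\delta,\ \ |b_j|\le|b_i|/2k\text{ for }j\ne i\bigr\}. \]
There are countably many pairs $(i,m_1)$. So it is enough to consider a compact subset $L$ of one of the sets of Lemma~\ref{lemma:shear}, on which the conclusion of Lemma~\ref{lemma:good} holds and $V(p)\cap B=\emptyset$ for a fixed pair $(i,m_1)$.

Let $(x,\omega)\in L$, and assume that $m-m_1$ is good for $x$. Take the cell of level $m+1$ containing $x$, and translate it in the coordinate $\tau_i$ by $\pm w\Lambda^{-m}/2$, choosing the sign so as to stay in the same cell of level $m$. We claim that, for $m$ large enough, the resulting child is disjoint from $L_\omega$. This will show that $L$ is $1/2$-porous.

Otherwise, for infinitely many $m$, we find such a pair $(x,\omega)$ and a point $x'\in L_\omega$ in that child. Denote the differences of their coordinates by $\Delta r_j$, $\Delta\tau_j$, $\Delta s_j$. Then
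\[ x'_j=x_j\,g^{(j)},\qquad g^{(j)}:=u_{-s_j}\,v_{\rho_j}\,a_{\Delta\tau_j}\,u_{s_j+\Delta s_j},\qquad\rho_j:=e^{\tau_j}\Delta r_j . \]
Set $H:=\Lambda^{m-m_1}$. By~\eqref{eq:drift}, uniformly for $|t|\le H$ as $m\to\infty$,
\[ u_{-t}\,g^{(j)}u_t=u_{b_j(t)}+o(1),\qquad b_j(t):=\Delta\tau_j\,t-\rho_j\,t^2 . \]
For $|t|\le H$ we have $|\rho_j|t^2\le\delta/\Lambda$ for all $j$, and $|\Delta\tau_j\,t|\le\delta/\Lambda$ for $j\ne i$. Moreover $|\Delta\tau_i|H$ differs from $\delta/2$ by at most $\delta/\Lambda$. Since $\Lambda=10^5k$, it follows that $|b_j(t)|\le1$ on $J:=[-H,H]$, and that $b(t)\in B$ on $W:=\{H/1000\le|t|\le H\}$. This gives conditions (b) and (c) of Lemma~\ref{lemma:shear}. Condition (a) holds because $m-m_1$ is good. After extracting a convergent subsequence, we get $p\in L$ with $V(p)\cap B\ne\emptyset$, a contradiction.
\end{proof}

We can now prove that $\zeta$ is ergodic. Let $E$ be an invariant set of positive measure. Choose $x^0$ so that $\zeta(E\cap K)>0$, take $\Omega$ reduced to a point, and $\lambda:=\zeta$. Porous sets are null, so Proposition~\ref{prop:P} gives $V(p)=\RR^k$ almost everywhere on $K$. By~\eqref{eq:decomposition}, the restriction of $\zeta$ to $E\cap E_K$ is then quasi-invariant under all shifts. But the shift action of $\RR^k$ is ergodic, being a product of ergodic flows. Hence $E$ is conull.

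Together with Lemma~\ref{lemma:PtoJ}, this proves (H1).

\subsection{Proof of Theorem~\ref{thm:main}, horocycle case: hypothesis (H2)}

For abelian covers, this step is part of the work of Pan~\cite{Pan}, who follows~\cite{Ratner,MO}. We include a proof for moderate surfaces. The reparametrization of horocycles by short loops which we use comes from~\cite{LL}. We keep the above notation with $k=1$, so that $Z=\Gamma\backslash G$. For a single particle, all large scales are good, in the following sense.

\begin{lemma}
\label{lemma:window}
There is $C>1$ such that, for almost every $x$ and all large enough $H$, we have $\Phi(x,H)\ge2\,\Phi(x,H/C)$.
\end{lemma}

\begin{proof}
Let $\Gamma_y$ be the stabilizer of $y\in Z$. We first claim that there is a compact set $\mathcal K\subset G$ such that, for all $y\in Z$ and $s_0\in[-1,1]$, some $h\in\Gamma_y\cap\mathcal K$ satisfies $h(s_0)\in(0.6,0.9)$, where $h$ acts as a M\"obius map. Indeed, the bounds on the injectivity radius pass to any Chabauty limit of the groups $\Gamma_y$. Such a limit is therefore a Fuchsian group whose limit set is the whole circle, and all its orbits on the circle are dense. The claim follows by compactness.

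Write $h=\left(\begin{smallmatrix}h_1&h_2\\h_3&h_4\end{smallmatrix}\right)$. Since $h$ and $h(s_0)$ are bounded, $|h_3s_0+h_4|$ is bounded away from $0$ and $\infty$. So there is a uniform $\epsilon>0$ such that, on $[s_0-\epsilon,s_0+\epsilon]$, the map $h$ takes values in $[1/2,1]$ and $|h_3s+h_4|$ remains bounded away from $0$ and $\infty$.

Let $x\in Z$, $H\ge1$ and $y:=xa_{\log H}$. Choose $s_0$ so that $H\cdot[s_0-\epsilon,s_0+\epsilon]$ carries a fixed positive proportion of the time $\Phi(x,H)$. From $yh=y$ we get
\[ xu_{Hs}=xu_{Hh(s)}\mat{(h_3s+h_4)^{-1}}{0}{h_3/H}{h_3s+h_4}. \]
The last matrix is bounded, and $h'(s)=(h_3s+h_4)^{-2}$. Hence there are a compact set $K'\supset K$ and $c_1>0$, independent of $x$ and $H$, such that the orbit of $x$ spends a time at least $c_1\Phi(x,H)$ in $K'$ during $[H/2,H]$.

Apply Hopf's theorem to $K'$ and $K$, on $[0,H]$ and on $[0,H/2]$, and subtract. We get $c_2>0$ such that, for almost every $x$ and all large $H$, the orbit spends a time at least $c_2\Phi(x,H)$ in $K$ during $[H/2,H]$. So $\Phi(x,H/2)\le(1-c_2)\Phi(x,H)$, and it remains to iterate.
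\end{proof}

Let $\lambda$ be an ergodic joining of $Z$ with the horocycle flow of another moderate surface. We take the latter as $\Omega$, and show that $\lambda$ is finite-to-one over $\Omega$. By ergodicity, $V(p)$ is almost everywhere a fixed group $V$. If we had $V=\RR$, then $\lambda$ would be the product of $\zeta$ with a finite measure, as in Lemma~\ref{lemma:PtoJ}, and its marginal on $\Omega$ would not be $\sigma$-finite. So $V$ is discrete.

Let $L$ be a compact subset of positive measure of one of the sets of Lemma~\ref{lemma:shear}, on which $\Theta_p$ is constant and Lemma~\ref{lemma:window} holds uniformly. Suppose that some fibre $L_\omega$ is infinite. Then it contains points $x$ and $xg_n$ with $g_n\neq1$ and $g_n\to1$. By~\eqref{eq:generic} and the discreteness of $V$, for large $n$ the element $g_n$ is not of the form $u_b$. Let $\beta_nt-\gamma_nt^2$ be the nonconstant part of the upper right entry in~\eqref{eq:drift} for $g_n$. Then $\theta_n:=\max(|\beta_n|,|\gamma_n|^{1/2})$ is positive and tends to $0$. Along a subsequence,
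\[ u_{-t/\theta_n}\,g_n\,u_{t/\theta_n}\longrightarrow u_{q(t)} \]
uniformly for $|t|\le1$, where $q$ is a nonzero polynomial with $q(0)=0$. Choose $\delta>0$ so small that $|q|\le1$ on $[-\delta,\delta]$ and that $B:=\{q(t):\delta/C\le|t|\le\delta\}$ misses $V$. Lemma~\ref{lemma:shear} applies with $J_n:=\{|t|\le\delta/\theta_n\}$ and $W_n:=\{\delta/(C\theta_n)\le|t|\le\delta/\theta_n\}$, and gives a contradiction.

So the fibres of $L$ are finite, and the conditional measures of $\lambda$ over $\Omega$ have atoms. The mass of the atom containing a point is an invariant function, hence a positive constant. This proves (H2), and ends the proof of Theorem~\ref{thm:main}. \qed

\section{Consequences}
\label{sec:consequences}

\begin{prop}
\label{prop:functor}
Let $(X_1,\mu_1)$ and $(X_2,\mu_2)$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item The suspensions are disjoint if and only if the bases have no joining.
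\item Every homomorphism from $X_1^*$ to $X_2^*$ is obtained by applying to all points a measure preserving homomorphism $\varphi:X_1\to X_2$. In particular, isomorphisms between the suspensions come from isomorphisms between the bases.
\end{enumerate}
\end{prop}

\begin{proof}
A Poisson joining is the product joining if and only if $\kappa_{\{1,2\}}=0$. If it is nonzero, $\kappa_{\{1,2\}}$ is a joining of the bases. Conversely, a small multiple of any joining of the bases can serve as $\kappa_{\{1,2\}}$. This proves~(1).

The graph of a homomorphism is an ergodic joining, hence a Poisson joining. Conditionally on $N_1$, the process $N_2$ is then a superposition of independent contributions. One is a Poisson process of intensity $\kappa_{\{2\}}$. The others come from the points $x\in N_1$, each of which receives at most one partner, with a law depending only on $x$. Since $N_2$ is a function of $N_1$, all these contributions are deterministic. So $\kappa_{\{2\}}=0$, and on an invariant set of positive measure $x$ has a well-defined partner $\varphi(x)$. This set is conull by ergodicity, and $\varphi_*\mu_1=\mu_2$. For an isomorphism, apply this also to the inverse.
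\end{proof}

Pan proved the following~\cite[Theorem~1.4]{Pan}. Let $\Gamma_1$ be normal in a cocompact lattice, with quotient $\ZZ$ or $\ZZ^2$, and let $\Gamma_2$ be discrete, torsion-free and non-elementary. Then every ergodic joining of the two horocycle flows is the image of a Haar measure on $(\Gamma_1\cap g_0^{-1}\Gamma_2g_0)\backslash G$ under $g\mapsto(\Gamma_1g,\Gamma_2g_0gu_b)$, where $b\in\RR$ and $\Gamma_1$ is commensurable with $g_0^{-1}\Gamma_2g_0$. Such a joining is the graph of an isomorphism only if $\Gamma_1=g_0^{-1}\Gamma_2g_0$, and this isomorphism preserves the Haar measure. Together with Theorem~\ref{thm:main}, this gives an explicit list of the ergodic joinings of the two suspensions. Proposition~\ref{prop:functor} yields:

\begin{corollary}
Let $\Gamma_1\backslash\mathbb H^2$ be a $\ZZ$- or $\ZZ^2$-cover of a compact surface, and let $\Gamma_2\backslash\mathbb H^2$ be moderate. Consider the suspensions of their horocycle flows, with intensities $\alpha_1$ and $\alpha_2$ times the measures induced by a fixed Haar measure of $G$.
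\begin{enumerate}
\item They are isomorphic if and only if $\alpha_1=\alpha_2$ and $\Gamma_1$ is conjugate to $\Gamma_2$.
\item They are disjoint if and only if $\Gamma_1$ is commensurable with no conjugate of $\Gamma_2$.
\item The centralizer of the first one is generated by the flow and by the orientation preserving isometries of the surface.
\end{enumerate}
\end{corollary}

All these flows have countable Lebesgue spectrum, so they cannot be told apart spectrally.

\begin{corollary}
Let $T$ be Chacon infinite transformation. Its suspensions of intensity $\alpha\mu$, $\alpha>0$, are pairwise non-isomorphic. Each of them commutes only with its powers, and has no nontrivial factor.
\end{corollary}

\begin{proof}
The first two assertions follow from Proposition~\ref{prop:functor} and the description of the self-joinings of $T$. For the last one we may assume that $\alpha=1$. In a Poisson self-joining we have $\kappa_{\{1,2\}}=\sum_jc_j\Delta_j$, where $c$ is a sub-probability measure on $\ZZ$. For $f\in L^1(\mu)\cap L^2(\mu)$,
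\[ \EE\bigl[N_2(f)-\mu(f)\,\big|\,N_1\bigr]=\sum_jc_j\bigl(N_1(f\circ T^j)-\mu(f)\bigr). \]
Let $\mathscr F$ be a factor. By Theorem~\ref{thm:main}, the relatively independent self-joining over $\mathscr F$ is an average of Poisson joinings. So the conditional expectation on $\mathscr F$ acts on the variables $N(f)-\mu(f)$ by the same formula, with $c$ replaced by its average $\bar c$. As it is a projection, $\bar c*\bar c=\bar c$. Hence $\bar c=\delta_0$ or $\bar c=0$. In the first case all the variables $N(f)$ are $\mathscr F$-measurable. In the second case the joining is the product joining, and $\mathscr F$ is trivial.
\end{proof}

\begin{remark}
We have not described all invariant point processes over these systems, nor all invariant Radon measures on products of horocycle flows. The proof avoids both questions, because the tuples of particles of a single Poisson process are known in advance to be distributed according to the product measure.
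\end{remark}

\appendix

\section{A criterion for Poisson processes}
\label{app}

\begin{theo}
\label{thm:poisson}
Let $(X,\mu,T)$ be a finite disjoint union of infinite measure preserving systems, called its pieces, such that all finite products of pieces are conservative and ergodic. Let $\widehat X$ be a standard Borel space with a Borel action of $\Ac$, and let $\pi:\widehat X\to X$ be Borel and equivariant. Let $\mathcal S$ be an equivariant simple point process on $\widehat X$, defined on an ergodic probability preserving system. Set $\kappa_k:=\EE[\mathcal S^{(k)}]$, and assume that
\begin{itemize}
\item for each $k$, the image of $\kappa_k$ in $X^k$ is at most a constant multiple of $\mu^{\otimes k}$;
\item almost every ergodic component of $\kappa_1$ is finite-to-one over $X$, and is one-to-one over $X$ if $\Ac=\ZZ$.
\end{itemize}
Then $\mathcal S$ is a Poisson process.
\end{theo}

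\begin{proof}
We first show that $\kappa_k$ is invariant under shifts. Write the ergodic decomposition as $\kappa_1=\int\kappa^\theta\,dP(\theta)$. Here $\theta(\cdot)$ is an invariant Borel function on $\widehat X$, the measure $\kappa^\theta$ is carried by the corresponding level set, and it is normalized so as to project onto the restriction $\mu^\theta$ of $\mu$ to one piece. By ergodicity, the conditional measure of $\kappa^\theta$ over $x$ is uniform on a finite set $F_\theta(x)$. Thus $\kappa_1$-almost every $e\in\widehat X$ belongs to $F_{\theta(e)}(\pi e)$.

Under $\kappa_k$, the conditional law of $(\theta(e_1),\ldots,\theta(e_k))$ given $(\pi e_1,\ldots,\pi e_k)$ is an invariant function on $X^k$. So it is constant on each product of pieces. Hence $\kappa_k$ is an integral of invariant measures $\tau$, indexed by $(\theta_1,\ldots,\theta_k)$, such that $\tau$ projects onto $\bigotimes_i\mu^{\theta_i}$ and is carried by the points with $e_i\in F_{\theta_i}(\pi e_i)$ for all $i$. It follows that $\tau\ll\bigotimes_i\kappa^{\theta_i}$.

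This last product is ergodic. If $\Ac=\ZZ$, it is isomorphic to $\bigotimes_i\mu^{\theta_i}$. If $\Ac=\RR$, it is a finite extension of this ergodic flow, so it has finitely many ergodic components. The shifts permute them, and do so trivially because $\RR^k$ has no proper subgroup of finite index. As the shift action is ergodic, there is only one component. In both cases $\tau=\bigotimes_i\kappa^{\theta_i}$, and $\kappa_k$ is invariant under shifts.

Now let $A\subset X$ have finite measure, and let $f_1,\ldots,f_k$ be Borel functions from $\widehat X$ to $[0,1]$ which vanish outside $\pi^{-1}A$. Set $f:=f_2\otimes\cdots\otimes f_k$. For every $t$,
\[ \kappa_k(f_1\otimes f)=\kappa_k\bigl((f_1\circ T^t)\otimes f\bigr)
=\EE\bigl[\mathcal S(f_1\circ T^t)\,\mathcal S^{(k-1)}(f)\bigr]+O\bigl(\mu(A\cap T^{-t}A)\bigr), \]
where the error comes from the tuples whose first point coincides with another one. Its Ces\`aro averages tend to $0$, since $X$ has no invariant set of finite positive measure. The two random variables are square integrable, so by the mean ergodic theorem the averages of the expectation tend to $\kappa_1(f_1)\,\kappa_{k-1}(f)$. By induction $\kappa_k=\kappa_1^{\otimes k}$ for all $k$, and $\mathcal S$ is Poisson.
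\end{proof}

\end{document}
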